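# Weighted Completion Time on Unrelated Machines Below the Kawaguchi–Kyan Bound via Gram–Schmidt Rounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the time-indexed LP for minimizing total weighted completion time on unrelated machines has integrality gap exactly $(1+\sqrt2)/2\approx1.2071$. We also give a polynomial-time algorithm, based on the configuration LP, whose approximation ratio is strictly smaller than this constant. The best previous ratio was $1.3168+\varepsilon$ (Tong–Xu, 2026). The ratio $(1+\sqrt2)/2+\varepsilon$ was known only for uniform Smith ratios (Kalaitzis–Svensson–Tarnawski, SODA 2017), so the algorithm is an improvement even there. Our main tool is a new dependent rounding that forms no groups of jobs. It runs a Gram–Schmidt walk in which every second fractional job on each machine is a pivot. The proofs use no computer assistance.

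## 1 Introduction

In unrelated machines scheduling we are given a set $\mathcal M$ of machines and a set $\mathcal J$ of jobs. Job $j$ has a positive weight $w_j$. Its size $p_{ij}$ on machine $i$ is a positive integer, or $\infty$ if it cannot run there. Each job must run without preemption on a single machine. The goal is to minimize $\sum_jw_jC_j$, where $C_j$ is the time at which $j$ completes. The problem is denoted $R||\sum_jw_jC_j$ and is APX-hard [HSW01].

Independent rounding achieves the ratio $1.5$ [SS99, Sku01, SS02]. Bansal, Srinivasan and Svensson [BSS16] were the first to do better, by creating strong negative correlation within groups of jobs. Better groupings and stronger correlations then gave $1.5-1/6000$ [Li17], $1.488$ [IS20], $1.45$ [IL23], $1.4$ [Har24] and $1.387$ [HLRV26]. The first three of these results round the time-indexed LP. Li [Li25] obtained $1.36+\varepsilon$ by iterative rounding, and Tong and Xu [TX26] improved his analysis to $1.3168+\varepsilon$.

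The natural target for this line of work is
$$\rho:=\frac{1+\sqrt2}{2}.$$
Kawaguchi and Kyan [KK86] proved that $\rho$ is the exact ratio of list scheduling by Smith's rule on *identical* machines. Kalaitzis, Svensson and Tarnawski [KST17] achieved $\rho+\varepsilon$ when $p_{ij}\in\{w_j,\infty\}$, where the order of the jobs on a machine is irrelevant.

### 1.1 Our Results

**Theorem 1.1.** *For some absolute constant $\varepsilon_0>0$, the problem $R||\sum_jw_jC_j$ has a randomized polynomial-time $(\rho-\varepsilon_0)$-approximation. The integrality gap of its configuration LP lies between $39/34>1.147$ and $\rho-\varepsilon_0$.*

**Theorem 1.2.** *The integrality gap of the time-indexed LP for $R||\sum_jw_jC_j$ is exactly $\rho$. Any feasible solution can be rounded in polynomial time so that the expected cost of every machine is at most $\rho$ times its LP cost.*

Theorem 1.2 determines the power of the relaxation used in [SS02, Li17, IS20, IL23]. Theorem 1.1 shows that this limit is not the approximability threshold of the problem.

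The constant $\varepsilon_0$ is tiny, and the true threshold remains open. Like [Li25, TX26], we use the standard assumption that a job's weight does not depend on the machine. Our results do not cover machine-dependent weights.

Both upper bounds rest on a rounding theorem, stated in the space $L^2(0,\infty)$. Let $\chi_\sigma$ be the indicator function of $(0,\sigma]$. A *staircase* is a finite nonnegative combination of functions $\chi_\sigma$. We write $u\preceq h$ if $u$ and $h-u$ are both staircases. Define
$$\theta:=2-\sqrt2,\qquad \psi(v,u):=\|v\|^2-\langle u,v\rangle+\tfrac65\|u-\theta v\|^2 .$$

**Theorem 1.3.** *Let $x$ be a fractional assignment, so $x_{ij}\ge0$ and $\sum_ix_{ij}=1$ for every job $j$. Let $v_{ij}=w_j\chi_{\sigma_{ij}}$, where the weights $w_j$ and the lengths $\sigma_{ij}$ are positive. A randomized polynomial-time algorithm outputs $X\in\{0,1\}^{\mathcal M\times\mathcal J}$ with the following properties.*

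1. *(Feasibility) $\sum_iX_{ij}=1$ for every job $j$.*
2. *(Marginals) $\mathbb E X_{ij}=x_{ij}$ for all $i$ and $j$.*
3. *(Small Variance) For every machine $i$, every staircase $h$, and every choice of staircases $u_j\preceq h$,*
$$\mathbb E\Big\|\sum_j(X_{ij}-x_{ij})v_{ij}\Big\|^2\le\frac14\|h\|^2+\sum_jx_{ij}\,\psi(v_{ij},u_j).$$

Under independent rounding the left-hand side can be arbitrarily close to $\sum_jx_{ij}\|v_{ij}\|^2$. In the third property the machine pays $\frac14\|h\|^2$ once, and in return every job receives a discount $\langle u_j,v_{ij}\rangle$. Different jobs may use the same part of $h$. The algorithm knows neither $h$ nor the $u_j$.

### 1.2 Our Techniques

Two earlier methods are closest to ours.

**Iterative Rounding within Classes [Li25].** Li divides the jobs into geometric classes by weight and marks one group per machine and class. He then shifts the fractional assignment along cycles and paths while preserving the fractional weight of each group. Such shifts close up around cycles because weights do not depend on machines. We use the same conservation law, but we have no classes or groups.

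**The Gram–Schmidt Walk [BDGL18].** This algorithm from discrepancy theory moves one pivot variable and uses the others to cancel as much of the pivot's vector as possible. The uncancelled parts are orthogonal, which yields variance bounds [HSSZ19]. It cannot be run separately on each machine, since the variables of a job must keep summing to one.

**Our Approach: Alternating Pivots.** The best approximation of $\chi_\sigma$ by other such functions uses only the two nearest lengths. So if we sort the fractional jobs of a machine by length, all jobs in odd positions can be pivots at once, and their residuals have disjoint supports. Each machine then offers half as many directions as it has fractional jobs, rounded up. Every fractional job is fractional on at least two machines. Together with the conservation law, this is just enough for a feasible move to exist.

The residuals that jobs have when they leave a machine's list are orthogonal, so Bessel's inequality divides $\frac14\|h\|^2$ among the jobs. The difficulty is that a job's residual grows as its neighbors leave, in an order we do not control. We handle this with a one-dimensional integral inequality (Lemma 3.4).

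### 1.3 Applying Theorem 1.3 to the Scheduling Problem

The *time-indexed LP* has a variable $x_{ijs}\ge0$ for each start time $s\in\{0,\dots,T-p_{ij}\}$, where $T$ is a sufficiently large horizon:
$$\min\sum_{i,j,s}w_j(s+p_{ij})x_{ijs}\quad\text{s.t.}\quad\sum_{i,s}x_{ijs}=1\ \ \forall j,\qquad\sum_j\sum_{s:\,s<t\le s+p_{ij}}x_{ijs}\le1\ \ \forall i,t.$$

The *configuration LP* chooses, for each machine $i$, a distribution over sets $f_i$ of jobs such that $\sum_i\Pr[j\in f_i]=1$ for all $j$. It minimizes $\sum_i\mathbb E\,\mathrm{cost}_i(f_i)$, where $\mathrm{cost}_i(f)$ is the optimal cost of running $f$ on $i$. For every fixed $\varepsilon>0$, a feasible solution within a factor $1+\varepsilon$ of its optimum can be found in polynomial time [SW13].

Set $\sigma_{ij}=p_{ij}/w_j$. Then $\|v_{ij}\|^2=w_jp_{ij}$ and $\langle v_{ij},v_{ik}\rangle=\min\{w_jp_{ik},w_kp_{ij}\}$. Write $v_i(f)=\sum_{j\in f}v_{ij}$. Running the jobs in nondecreasing order of $\sigma_{ij}$ is optimal [Smi56], so
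$$2\,\mathrm{cost}_i(f)=\|v_i(f)\|^2+\sum_{j\in f}\|v_{ij}\|^2.\tag{1}$$
This is the inner product representation of [CCG+11], with sizes and weights exchanged as in [Li25]. Once marginals are preserved, the expected cost depends only on the variance in Theorem 1.3.

We lower bound the LP cost in terms of the distance from each $v_{ij}$ to the set $\{u:u\preceq h\}$. This strengthens the water-filling bounds of [FHL26, TX26, ASV26], which treat each prefix of the Smith order separately. For the right $h$, the two bounds differ by exactly the factor $\rho$, up to terms that are in our favor.

To go below $\rho$, we show that a nearly tight solution consists of well-separated clusters of almost equal big jobs, surrounded by small jobs. In a nearly tight solution of the configuration LP these small jobs must be fractional, so we can make them avoid the big ones. The plan of exploiting the structure of nearly tight configuration LP solutions was used for budgeted allocation by Kalaitzis [Kal16].

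### 1.4 Other Related Work

On identical machines the problem has a PTAS [SW00], and Chan, Muriel and Simchi-Levi [CMS98] derived the upper bound $\rho$ on LP integrality gaps from [KK86]. For unrelated machines, the previous lower bound on the gap of the configuration LP was $1.08$ [KST17]. With release dates, a $1.8786$-approximation is known [IL16].

### 1.5 Organization

Section 2 describes the rounding procedure, and Section 3 proves Theorem 1.3. Section 4 gives the scheduling algorithm. Section 5 analyzes it and proves the upper bounds in Theorems 1.1 and 1.2. Section 6 proves the lower bounds.

## 2 Rounding Procedure Yielding Small Variance

### 2.1 Preliminaries

An *edge* is a pair $e=(i,j)$. We write $w_e=w_j$, $\sigma_e=\sigma_{ij}$ and $v_e=v_{ij}$. The algorithm maintains a shrinking set of *active* edges. Each machine lists its active edges in nonincreasing order of length, with ties broken in a fixed way.

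Consider an active edge $e$ of length $\sigma$. Let $b$ be the length of its predecessor in the list, or $\infty$ if there is none. Let $a$ be the length of its successor, or $0$ if there is none. Put $\lambda=(\sigma-a)/(b-a)$ if $a<b<\infty$, and $\lambda=0$ otherwise. The *residual* of $e$ is
$$r_e:=w_e\big(\chi_\sigma-\lambda\chi_b-(1-\lambda)\chi_a\big),$$
where $\chi_0=0$ and the term $\lambda\chi_b$ is omitted when $\lambda=0$.

**Lemma 2.1.** *(a) The residual $r_e$ vanishes outside $(a,b]$. It is the component of $v_e$ orthogonal to the vectors of the other active edges of the machine.*

*(b) Suppose $r_e\neq0$ and $u$ is a staircase. Then $\langle u,r_e\rangle/\|r_e\|^2$ is nonnegative, and it does not decrease when other edges cease to be active.*

*Proof.* If $\sigma\in\{a,b\}$, then $r_e=0$ and $v_e$ is a multiple of a neighbor's vector, so the lemma holds. Otherwise $r_e$ equals $w_e(1-\lambda)$ on $(a,\sigma]$, equals $-w_e\lambda$ on $(\sigma,b]$, and is zero elsewhere. Hence
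$$\langle\chi_s,r_e\rangle=w_e(1-\lambda)(\sigma-a)\,\mathrm{hat}(s).$$
Here $\mathrm{hat}$ is $0$ outside $(a,b)$, equals $1$ at $\sigma$, and is linear on $[a,\sigma]$ and on $[\sigma,b]$. If $b=\infty$, it equals $1$ for all $s\ge\sigma$.

No other active length lies in $(a,b)$, so $r_e$ is orthogonal to the other active vectors. The difference $v_e-r_e$ lies in their span, which proves (a).

Since $\|r_e\|^2=\langle v_e,r_e\rangle$, we get $\langle\chi_s,r_e\rangle/\|r_e\|^2=\mathrm{hat}(s)/w_e$. This is nonnegative and does not decrease when $(a,b)$ widens. Part (b) follows by linearity. ∎

We also define a direction $d^e$, indexed by edges. Its entry is $1/w_e$ at $e$, is $-\lambda/w_{e'}$ at the predecessor $e'$, and is $-(1-\lambda)/w_{e''}$ at the successor $e''$, whenever these neighbors exist. All other entries are zero. Then
$$\sum_{e'}d^e_{e'}v_{e'}=r_e/w_e,\qquad\text{and}\qquad\sum_{e'}w_{e'}d^e_{e'}=0\ \text{ if $e$ has a successor.}\tag{2}$$

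### 2.2 Rounding Algorithm

Initially $X=x$, and the active edges are those with $0<x_e<1$. We repeat the following iteration until no edge is active.

> 1. If some active edge has $X_e\in\{0,1\}$, *retire* one such edge from the active set and end the iteration.
> 2. Otherwise, call an edge a *pivot* if it is in an odd position of its machine's list. Find a nonzero combination $d=\sum_{e\text{ pivot}}\alpha_ed^e$ such that $\sum_id_{ij}=0$ for every job $j$.
> 3. Let $s_+,s_->0$ be maximal such that $X+s_+d$ and $X-s_-d$ have all entries in $[0,1]$. Move to the first point with probability $s_-/(s_++s_-)$, and to the second otherwise.

## 3 Proof of Theorem 1.3

### 3.1 First and Second Properties and Running Time

**Lemma 3.1.** *The direction $d$ in Step 2 exists.*

*Proof.* Let machine $i$ have $n_i$ active edges. In Step 2 all active edges are fractional and all other edges are integral. A job with an active edge therefore has at least two. So there are at most $\frac12\sum_in_i$ nontrivial equations in the $\sum_i\lceil n_i/2\rceil$ unknowns $\alpha_e$.

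If some $n_i$ is odd, there are more unknowns than equations. If all $n_i$ are even, then every pivot has a successor. By (2), the equations multiplied by the weights $w_j$ then sum to zero, so one of them is redundant.

In both cases there is a solution $\alpha\ne0$. No two pivots are neighbors, so $d_e=\alpha_e/w_e$ for every pivot $e$. Hence $d\neq0$. ∎

Every move keeps $X$ a fractional assignment and has mean zero. It also makes an active edge integral, so it is followed by a retirement. Thus there are at most $2|\mathcal M||\mathcal J|$ iterations, and the first two properties hold.

The linear system for $d$ depends only on the input and the active set, so $d$ can be taken to be an integer vector of polynomial bit length. A move multiplies the common denominator of $X$ by at most one entry of $d$. The running time is therefore polynomial.

### 3.2 Third Property

#### 3.2.1 Proof Outline

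Fix the machine $i$, the staircase $h$, and the staircases $u_e:=u_j$ for $e=(i,j)$. Writing $z=u-\theta v$, we have
$$\psi(v,u)=(1-\theta)\|v\|^2-\langle z,v\rangle+\tfrac65\|z\|^2\ge0\tag{3}$$
for all vectors $v,u$, because $4\cdot\frac65(1-\theta)>1$. We may therefore ignore edges that are never active. Sums over $e$ below range over the remaining edges of machine $i$.

Let $X_e^t$ and $r_e^t$ be the value and the residual of $e$ at the start of iteration $t=0,1,\dots$. Both stay constant after $e$ retires, and the superscript $\infty$ denotes final values. Set $r_e^{-1}=0$ and
$$c_e^t:=\|r_e^t\|^2,\qquad\Lambda_e^t:=\langle u_e,r_e^t\rangle^2/c_e^t\quad(\text{with }\Lambda_e^t:=0\text{ if }c^t_e=0).$$
By Lemma 2.1, both sequences are nondecreasing in $t$. We write $\Delta c^t=c^t-c^{t-1}$, and likewise for $\Lambda$ and $r$.

We first split the variance among the edges. We then bound the share of $e$ by $x_e\psi(v_e,u_e)+\frac14\mathbb E\Lambda_e^\infty$. Finally we show that $\sum_e\Lambda_e^\infty\le\|h\|^2$.

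#### 3.2.2 Splitting the Variance

**Lemma 3.2.** $\displaystyle\mathbb E\Big\|\sum_e(X_e^\infty-x_e)v_e\Big\|^2\le\sum_e\mathbb E\sum_t\Delta c_e^t\,X_e^t(1-X_e^t).$

*Proof.* By (2), a move in iteration $t$ changes $\sum_eX_ev_e$ by $\sum_{e\text{ pivot}}(X_e^{t+1}-X_e^t)r_e^t$. The residuals of the pivots have disjoint supports. So the squared norm of this change is at most $\sum_ec_e^t(X_e^{t+1}-X_e^t)^2$.

Martingale increments are orthogonal. Hence the left-hand side of the lemma is at most
$$\sum_e\mathbb E\sum_tc_e^t(X_e^{t+1}-X_e^t)^2=\sum_e\mathbb E\sum_t\Delta c_e^t\sum_{t'\ge t}(X_e^{t'+1}-X_e^{t'})^2.$$
Condition on the history up to the start of iteration $t$, which determines $\Delta c_e^t$. The innermost sum then has expectation $X_e^t(1-X_e^t)$, because $X_e$ is a martingale that ends in $\{0,1\}$. ∎

#### 3.2.3 The Share of One Edge

In this part we fix an edge $e$ and drop it from the notation.

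**Lemma 3.3.** *In every run of the algorithm, $\sum_t\big(\Delta c^t-\sqrt{\Delta c^t\,\Delta\Lambda^t}\big)\le\psi(v,u)$.*

The proof uses the following inequality, which we prove in Section 3.2.5.

**Lemma 3.4.** *Let $\omega$ be a step function on $(0,c]$ whose running average $D(y)=\frac1y\int_0^y\omega$ is nonnegative and nondecreasing. Then $\omega\ge D$ almost everywhere, and*
$$\int_0^c\Big(\omega-\sqrt{2\omega D-D^2}\Big)\,dy\le\frac7{10}\int_0^c(\omega-1)^2\,dy.$$

*Proof of Lemma 3.3.* By (3) we may assume $c^\infty>0$. The vectors $r^t$ are the projections of $v$ onto an increasing chain of subspaces. So the increments $\Delta r^t$ are pairwise orthogonal, and $\langle v,\Delta r^t\rangle=\|\Delta r^t\|^2=\Delta c^t$. Let $P$ be the orthogonal projection onto their span. Then $Pv=r^\infty$.

On each nonempty interval $(c^{t-1},c^t]$, define $\omega=\langle u,\Delta r^t\rangle/(\theta\Delta c^t)$. Then
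$$\theta\int_0^{c^t}\omega=\langle u,r^t\rangle,\qquad\theta^2\int_0^{c^\infty}(\omega-1)^2=\|Pu-\theta Pv\|^2.$$

The running average satisfies $D(c^t)=\langle u,r^t\rangle/(\theta c^t)$ whenever $c^t>0$. By Lemma 2.1(b), these values are nonnegative and nondecreasing in $t$. Also, $D$ is constant on the first interval and monotone on each later one. So Lemma 3.4 applies.

We have $\Lambda^t=\theta^2c^tD(c^t)^2$ and $(yD^2)'=2\omega D-D^2$. The Cauchy–Schwarz inequality gives
$$\sqrt{\Delta c^t\,\Delta\Lambda^t}\ge\theta\int_{c^{t-1}}^{c^t}\sqrt{2\omega D-D^2}\,dy.$$
Summing over $t$ and applying Lemma 3.4, we obtain
$$\sum_t\big(\Delta c^t-\sqrt{\Delta c^t\Delta\Lambda^t}\big)\le\|Pv\|^2-\langle Pu,Pv\rangle+\frac7{10\theta}\|Pu-\theta Pv\|^2\le\psi(Pv,Pu),$$
since $7/(10\theta)<6/5$. Finally, $\psi(v,u)=\psi(Pv,Pu)+\psi(v-Pv,u-Pu)$, and the last term is nonnegative by (3). ∎

#### 3.2.4 Putting All Pieces Together

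By the AM–GM inequality, $\Delta c\,X^2+\frac14\Delta\Lambda\ge X\sqrt{\Delta c\,\Delta\Lambda}$. So for every edge,
$$\sum_t\Delta c^tX^t(1-X^t)\le\tfrac14\Lambda^\infty+\sum_tX^t\big(\Delta c^t-\sqrt{\Delta c^t\Delta\Lambda^t}\big).$$
The last bracket is known at the start of iteration $t$. Replacing the factor $X^t$ in front of it by $X^\infty$ therefore leaves the expectation unchanged. Since $X^\infty\ge0$, Lemma 3.3 gives
$$\mathbb E\sum_t\Delta c_e^tX_e^t(1-X_e^t)\le\tfrac14\mathbb E\Lambda_e^\infty+x_e\psi(v_e,u_e).\tag{4}$$

Edges retire one at a time. Suppose $e$ retires before $e'$. Then $r_e^\infty$ is orthogonal to the vectors of all edges that remain active, while $r_{e'}^\infty$ lies in their span. So the final residuals are pairwise orthogonal.

Lemma 2.1(b), applied to $u_e$ and to $h-u_e$, gives $0\le\langle u_e,r_e^\infty\rangle\le\langle h,r_e^\infty\rangle$. By Bessel's inequality, $\sum_e\Lambda_e^\infty\le\|h\|^2$. Summing (4) over $e$ and using Lemma 3.2 proves the third property.

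#### 3.2.5 Proof of Lemma 3.4

We have $yD'=\omega-D$, so $\omega\ge D$. Define
$$\ell(\tau):=\min\{\tfrac52\tau,\sqrt\tau\},\qquad g(D):=2\int_D^1\frac{\tau-D}{\ell(\tau)}\,d\tau.$$
The two branches of $\ell$ meet at $\tau=4/25$. The function $g$ is continuous and nonnegative on $[0,\infty)$, and $g(0)=1.376$.

It suffices to show, away from the jumps of $\omega$, that
$$\frac d{dy}\big(y\,g(D)\big)+2\omega-2\sqrt{2\omega D-D^2}\le\tfrac75(\omega-1)^2.\tag{5}$$
Indeed, the first term integrates to $c\,g(D(c))\ge0$.

On an initial interval where $D=0$ we also have $\omega=0$, and (5) reads $1.376\le1.4$. Elsewhere $0<D\le\omega$, and the left-hand side of (5) equals
$$H(D,\omega):=2\int_D^1\frac{\tau-\omega}{\ell(\tau)}\,d\tau+2\omega-2\sqrt{2\omega D-D^2}.$$
We maximize $H$ over $D\in(0,\omega]$. Its derivative is
$$\frac{\partial H}{\partial D}=2(\omega-D)\Big(\frac1{\ell(D)}-\frac1{\sqrt{2\omega D-D^2}}\Big).$$
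For $D<\omega$ this has the sign of $2\omega-D-\min\{\frac{25}4D,1\}$, which is decreasing in $D$.

**Case 1: $\omega\ge1$.** The maximum is at $D=\omega$. It equals $g(\omega)\le(\omega-1)^2$, because $\ell\ge1$ on $[1,\omega]$.

**Case 2: $29/50\le\omega<1$.** The maximum is at $D=s^2$, where $2\omega=1+s^2$ and $2/5\le s<1$. It equals
$$\tfrac43(1-s^3)-2(1+s^2)(1-s)+(1-s)^2=\tfrac13(1-s)^2(1+2s).$$
This is at most $\frac13(1-s^2)^2=\frac43(\omega-1)^2$.

**Case 3: $0<\omega<29/50$.** The maximum is at $D=8\omega/29<4/25$, where $\sqrt{2\omega D-D^2}=\frac52D$. Splitting the integral at $4/25$, we find that it equals
$$(1.248-2.4\,\omega)+\Big(0.128-0.8D+0.8\,\omega\ln\frac{25D}4\Big)+2\omega-5D=1.376-2\omega+0.8\,\omega\ln\frac{50\omega}{29}.$$
Since $\ln z\le z-1$, this is at most $1.376-2.8\,\omega+\frac{40}{29}\omega^2\le1.4(\omega-1)^2$.

This proves (5) and completes the proof of Theorem 1.3. ∎

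## 4 Unrelated Machines Scheduling: Rounding Algorithm

A *fractional schedule* gives each machine $i$ a random multiset $f_i$ of jobs. We let $x_{ij}$ be the expected multiplicity of $j$ in $f_i$, and require that $x$ be a fractional assignment. The cost of machine $i$ is $\mathbb E\,\mathrm{cost}_i(f_i)$, where copies count as distinct jobs.

A solution of the configuration LP is a fractional schedule in which every $f_i$ is a set. A solution of the time-indexed LP also yields a fractional schedule, with $x_{ij}=\sum_sx_{ijs}$ and no larger cost on any machine. To see this, note that the capacity constraints of a machine form an interval matrix, which is totally unimodular. So the machine's variables are a convex combination of feasible schedules of multisets of jobs.

On machine $i$ we consider only jobs with $x_{ij}>0$. Let
$$L_i:=\sum_jx_{ij}v_{ij},\qquad h_i:=L_i/\rho,$$
and let $u_{ij}$ be the point nearest to $v_{ij}$ in the polytope $\{u:u\preceq h_i\}$. We construct two assignments. In both, each machine runs its jobs by Smith's rule.

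**First schedule.** Apply Theorem 1.3 to $x$. This is the whole algorithm for Theorem 1.2.

**Second schedule.** Let $\beta=10^{-6}$, and let $\eta>0$ be a sufficiently small absolute constant.

1. On each machine $i$, label every job *big* or *small*. Big jobs must satisfy $\|u_{ij}-\theta v_{ij}\|\le\eta^4\|v_{ij}\|$, and small jobs must satisfy $\|u_{ij}-\theta v_{ij}\|\ge\frac12\eta^4\|v_{ij}\|$. The two ranges overlap, so it suffices to solve the convex quadratic program for $u_{ij}$ approximately.

2. Sort the big jobs of each machine by length. Cut the list wherever consecutive lengths differ by a factor of more than $2$, and call the pieces *clusters*. For a cluster $K$ on machine $i$, let $w_K,\sigma_K,v_K$ be the weight, length and vector of an arbitrary member. Let $I_K=[\sigma_K/(1+\eta)^2,\ \sigma_K(1+\eta)^2]$, and let $K^\circ$ be the set of small jobs on $i$ with length in $I_K$.

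3. Draw an independent uniform sign $\xi_K$ for each cluster. For $K$ on machine $i$, set $\gamma_{ij}=\xi_K/10$ if $j\in K$, and $\gamma_{ij}=-\beta\xi_K$ if $j\in K^\circ$. All other $\gamma_{ij}$ are zero. Let
$$x'_{ij}:=x_{ij}\Big(1+\gamma_{ij}-\sum_{i'}x_{i'j}\gamma_{i'j}\Big).$$
This is a fractional assignment with $x'\le1.2\,x$.

4. Round $x'$ by Lemma 5.5 below.

For Theorem 1.1, we solve the configuration LP approximately and return the cheaper of the two schedules.

## 5 Unrelated Machines Scheduling: Analysis

Define
$$Z_i:=2\,\mathbb E\,\mathrm{cost}_i(f_i),\qquad Q_i:=\sum_jx_{ij}\|v_{ij}\|^2,$$
$$S_i:=\sum_jx_{ij}\|u_{ij}-\theta v_{ij}\|^2,\qquad S'_i:=\mathbb E\|v_i(f_i)-h_i\|^2-\sum_jx_{ij}\|v_{ij}-u_{ij}\|^2.$$
Let $Z,Q,S,S'$ be the sums of these quantities over all machines. By (1) and convexity, $Z_i\ge Q_i+\|L_i\|^2$.

### 5.1 The First Schedule

Let $\delta_i(v):=\min_{u\preceq h_i}\|v-u\|^2$.

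**Lemma 5.1.** *List a multiset $f$ of jobs in nonincreasing order of length on machine $i$, and cut the list into consecutive blocks $B_1,\dots,B_k$. Then*
$$\sum_l\delta_i(v_i(B_l))\le\|v_i(f)-h_i\|^2.$$
*In particular, $S'_i\ge0$.*

*Proof.* Let $W_l$ be the total weight of $B_l$, and let $s_l=W_1+\dots+W_{l-1}$. Define $\phi_l(y)=\min\{W_l,(y-s_l)_+\}$. Every value of the function $v_i(f)$ is the weight of a prefix of the list, so $\phi_l\circ v_i(f)=v_i(B_l)$.

Both $\phi_l(y)$ and $y-\phi_l(y)$ are nondecreasing and vanish at $0$. Hence $\phi_l\circ h_i\preceq h_i$.

The $\phi_l$ increase with slope one on disjoint intervals, so $\sum_l|\phi_l(y)-\phi_l(y')|\le|y-y'|$. It follows that
$$\sum_l\big(v_i(B_l)-\phi_l\circ h_i\big)^2\le\big(v_i(f)-h_i\big)^2$$
pointwise. Integrating proves the first claim. For the second, use singleton blocks and take expectations. ∎

**Lemma 5.2.** *For every machine $i$,*
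$$\rho Z_i=Q_i+\|L_i\|^2+\tfrac14\|h_i\|^2+\sum_jx_{ij}\big(\|v_{ij}\|^2-\langle u_{ij},v_{ij}\rangle\big)+\rho S_i+\rho S'_i.$$

*Proof.* Since $\mathbb E\,v_i(f_i)=\rho h_i$, equation (1) gives
$$Z_i=Q_i+(2\rho-1)\|h_i\|^2+\sum_jx_{ij}\|v_{ij}-u_{ij}\|^2+S'_i.$$
Multiply by $\rho$, and use $\rho(2\rho-1)=\rho^2+\frac14$ together with the identity
$$(\rho-1)\|v\|^2+\rho\|v-u\|^2=\|v\|^2-\langle u,v\rangle+\rho\|u-\theta v\|^2.$$
The identity holds because $1+\rho\theta^2=2\rho-1$ and $1+2\rho\theta=2\rho$. ∎

**Corollary 5.3.** *In the first schedule, twice the expected cost of machine $i$ is at most $\rho Z_i-S_i/150$.*

*Proof.* By (1) and the marginals, twice the expected cost equals
$$Q_i+\|L_i\|^2+\mathbb E\Big\|\sum_j(X_{ij}-x_{ij})v_{ij}\Big\|^2.$$
Apply Theorem 1.3 with $h_i$ and the $u_{ij}$, and compare with Lemma 5.2. This gives the bound $\rho Z_i-(\rho-\frac65)S_i-\rho S_i'$. We have $S'_i\ge0$ and $\rho-\frac65>\frac1{150}$. ∎

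This proves the upper bound in Theorem 1.2.

### 5.2 The Second Schedule

From now on the fractional schedule comes from the configuration LP. If $S>\eta^{10}Z$, the first schedule already beats $\rho$ by a constant. So we assume $S\le\eta^{10}Z$. Then the small jobs satisfy
$$Q_{\rm sm}:=\sum_i\sum_{j\text{ small on }i}x_{ij}\|v_{ij}\|^2\le4\eta^2Z.\tag{6}$$

All constants hidden in $O(\cdot)$ are absolute. For a cluster $K$ on machine $i$, define
$$M_K:=\sum_{j\in K}x_{ij},\qquad A_K:=\sum_{k\in K^\circ}x_{ik}\frac{w_k}{w_K},\qquad F_K:=\sum_{k\in K^\circ}x_{ik}(1-x_{ik})\frac{w_k}{w_K}.$$
Let $N:=\sum_K\|v_K\|^2$, where the sum is over the clusters of all machines.

#### 5.2.1 Structure of the Clusters

**Lemma 5.4.**

*(a) Within a cluster, lengths differ by a factor of at most $(1+\eta)^2$, and weights by a factor of $1+O(\eta)$. Lengths in different clusters of a machine differ by a factor of more than $1/(2\eta^2)$. In particular, the intervals $I_K$ of a machine are disjoint.*

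*(b) $0.70\le M_K+A_K\le0.71$ for every cluster $K$.*

*(c) $\sum_i\|h_i\|^2\ge(\theta^2-O(\eta))N$. In particular, $N=O(Z)$.*

*(d) The sum of $\langle v_K,v_{K'}\rangle$ over all pairs of distinct clusters on a common machine is $O(\eta N)$.*

*Proof.* Fix a machine and omit its index. For an interval $I$, let
$$\mu(I)=\frac1\rho\sum_{k:\sigma_k\in I}x_kw_k.$$
This is the total coefficient in $h$ of the functions $\chi_s$ with $s\in I$. We claim that every big job $j$ satisfies
$$\mu\big([\sigma_j/(1+\eta),\,(1+\eta)\sigma_j]\big)\ge(\theta-\eta)w_j,\qquad\mu\big([\eta^2\sigma_j,\,\sigma_j/\eta^2]\big)\le(\theta+\eta)w_j.\tag{7}$$
We call these two intervals the *narrow* and the *wide* window of $j$.

To prove (7), rescale so that $w_j=\sigma_j=1$. The function $u_j$ is nonincreasing, and $\|u_j-\theta\chi_1\|^2\le\eta^8$. Therefore
$$u_j\big(1/(1+\eta)\big)\ge\theta-\eta/2,\qquad u_j(1+\eta)\le\eta/2,\qquad u_j(\eta^2)\le\theta+\eta/2,$$
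since a violation would cause an error of at least $\eta/2$ on an interval of length at least $\eta^2$. As $u_j\preceq h$, the first two bounds give the first inequality in (7).

For $s$ in the wide window we have $\langle v_j-u_j,\chi_s\rangle\ge(1-\theta)\eta^2-\eta^3>0$. Since $u_j$ is the nearest point to $v_j$, its coefficient of $\chi_s$ must be as large as possible, namely equal to that of $h$. So the wide window has $\mu$-measure at most $u_j(\eta^2)$. This proves (7).

(a) Suppose the lengths of two big jobs $j,k$ differ by a factor of at most $1/(2\eta^2)$. Then both narrow windows lie in both wide windows, and (7) gives $w_j/w_k=1\pm O(\eta)$. The narrow windows must intersect, since otherwise $(\theta-\eta)(w_j+w_k)\le(\theta+\eta)\min\{w_j,w_k\}$. So the lengths differ by a factor of at most $(1+\eta)^2$. Part (a) follows from this dichotomy.

(b) By (7), $\mu(I_K)=(\theta\pm\eta)w_K$. The jobs with length in $I_K$ are exactly those of $K\cup K^\circ$. Hence $M_K+A_K=\rho\theta\pm O(\eta)$, and $\rho\theta=1/\sqrt2$.

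(c) We have $h\ge\sum_K\mu(I_K)\chi_{\sigma_K/(1+\eta)^2}$ pointwise. Square, drop the nonnegative cross terms, and integrate. The second statement follows from $\|h_i\|^2\le Z_i$.

(d) If $K$ and $K'$ are $k$ positions apart in the order of lengths, then (a) gives $\langle v_K,v_{K'}\rangle\le(\sqrt2\,\eta)^k\|v_K\|\|v_{K'}\|$. Apply the AM–GM inequality and sum the geometric series. ∎

#### 5.2.2 The Final Rounding Step

For vectors $y,z$ indexed by edges, define
$$\Gamma(y,z):=\sum_i{\sum_{(j,k)}}'\,y_{ij}z_{ik}\langle v_{ij},v_{ik}\rangle,\qquad\Phi(y):=2\sum_{i,j}y_{ij}\|v_{ij}\|^2+\Gamma(y,y).$$
The primed sum is over all ordered pairs of jobs, equal or distinct, that do not both belong to one cluster of machine $i$. The next lemma is a standard use of pipage rounding [AS04].

**Lemma 5.5.** *From $x'$ we can compute in polynomial time a schedule of cost at most $\frac12(1+O(\eta))\Phi(x')$.*

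*Proof.* A *slot* of a machine is either a cluster or a single small job. For a slot $G$ of machine $i$, let $\bar v_G=w\chi_\sigma$, where $w$ and $\sigma$ are the largest weight and the largest length in $G$. Let $y(G)=\sum_{j\in G}y_{ij}$. Define
$$\bar\Phi(y):=2\sum_Gy(G)\|\bar v_G\|^2+\sum_{G\ne G'}y(G)y(G')\langle\bar v_G,\bar v_{G'}\rangle,$$
where the second sum is over ordered pairs of slots on a common machine. By Lemma 5.4, $\bar\Phi(x')\le(1+O(\eta))\Phi(x')$. Also $x'(G)\le1$ for every slot, since $1.2\cdot0.71<1$.

Start from $y=x'$, and consider the bipartite graph of fractional edges between slots and jobs. Take a cycle, or a maximal path if there is no cycle. Alternately increase and decrease $y$ along it by a common amount.

Along a cycle, no slot total changes. A maximal path has slots at both ends, and only these two totals change, in opposite directions. Each end slot has just one nonzero edge, so its total stays at most one. In both cases $\bar\Phi$ is concave in the amount shifted. So we can make another edge integral without increasing $\bar\Phi$.

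In the end each slot receives at most one job. By (1), twice the cost is then at most $\bar\Phi(y)$. ∎

#### 5.2.3 Three Sources of Gain

We gain from a cluster if $M_K$ is far from $\theta/2$, if $F_K$ is small, or if $F_K$ is large. The next three lemmas treat these cases.

**Lemma 5.6.** $\displaystyle\Phi(x)\le\rho Z-\sum_K(M_K-\theta/2)^2\|v_K\|^2-S'+O(\eta Z).$

*Proof.* By Lemma 5.4(a) and (c),
$$\Phi(x)\le2Q+\sum_i\|L_i\|^2-\sum_KM_K^2\|v_K\|^2+O(\eta Z).$$
By Lemma 5.2,
$$\rho Z\ge2Q+\sum_i\|L_i\|^2+\tfrac14\sum_i\|h_i\|^2-\sum_{i,j}x_{ij}\langle u_{ij},v_{ij}\rangle+S'.$$
The Cauchy–Schwarz inequality and (6) give
$$\sum_{i,j}x_{ij}\langle u_{ij},v_{ij}\rangle\le\theta Q+\sqrt{SQ}\le\theta\sum_KM_K\|v_K\|^2+O(\eta Z).$$
Combine these three inequalities with Lemma 5.4(c). ∎

The next lemma is the only place where we need configurations to be sets.

**Lemma 5.7.** $\displaystyle S'\ge\frac12\sum_K(A_KM_K-F_K)_+\|v_K\|^2-Q_{\rm sm}.$

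*Proof.* Fix a machine, omit its index, and fix a configuration $f$. Let $n_K=|f\cap K|$. For each cluster with $n_K\ge1$, the set $B=f\cap(K\cup K^\circ)$ is a consecutive block of $f$.

Pick $j\in f\cap K$. The function $\delta$ is convex, and its gradient at $v_j$ is $2(v_j-u_j)$. Hence
$$\delta(v(B))\ge\delta(v_j)+\sum_{k\in B\setminus\{j\}}2\langle v_j-u_j,v_k\rangle\ge\delta(v_j)+0.8\,\|v_K\|^2\sum_{k\in B\setminus\{j\}}\frac{w_k}{w_K}.$$
The last step uses that $j$ is big and that $2(1-\theta)>0.82$.

For $k\in K$ we have $\delta(v_k)\le0.2\|v_K\|^2$, since $(1-\theta)^2<0.18$. For $k\in K^\circ$ we have $\delta(v_k)\le\|v_k\|^2$. Therefore
$$\delta(v(B))-\sum_{k\in B}\delta(v_k)\ge\tfrac12Y_K\|v_K\|^2-\sum_{k\in f\cap K^\circ}\|v_k\|^2,$$
where
$$Y_K:=(n_K-1)_++\mathbf 1[n_K\ge1]\sum_{k\in f\cap K^\circ}\frac{w_k}{w_K}.$$
Apply Lemma 5.1 with these blocks, taking all other jobs as singleton blocks. Take expectations and sum over machines. This gives $S'\ge\frac12\sum_K\mathbb E[Y_K]\,\|v_K\|^2-Q_{\rm sm}$.

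It remains to bound $\mathbb EY_K$, which is clearly nonnegative. Let $\nu=\mathbb E(n_K-1)_+$, so that $\Pr[n_K\ge1]=M_K-\nu$. Since $f$ is a set, $\Pr[k\notin f]=1-x_k$. Hence
$$\Pr[n_K\ge1,\ k\in f]\ge x_k\Pr[n_K\ge1,\ k\in f]\ge x_k\big(M_K-\nu-(1-x_k)\big).$$
As $A_K\le1$, we get $\mathbb EY_K\ge\nu+A_K(M_K-\nu)-F_K\ge A_KM_K-F_K$. ∎

**Lemma 5.8.** $\displaystyle\mathbb E\,\Phi(x')\le\Phi(x)-\frac\beta{20}\sum_KM_KF_K\|v_K\|^2+4\beta^2Z+O(\eta Z).$

*Proof.* For a cluster $K$ on machine $i'$, define $y^K_{ij}=x_{ij}(\mathbf 1[i=i']-x_{i'j})$ if $j\in K$, and $y^K_{ij}=0$ otherwise. Define $z^K$ in the same way with $K^\circ$ in place of $K$. Let $y=\sum_K\xi_Ky^K$ and $z=\sum_K\xi_Kz^K$.

Then $x'=x+y/10-\beta z$, and $|y|,|z|\le2x$ entrywise. The signs are independent and have mean zero, so
$$\mathbb E\,\Phi(x')=\Phi(x)+\tfrac1{100}\mathbb E\,\Gamma(y,y)-\tfrac\beta5\sum_K\Gamma(y^K,z^K)+\beta^2\,\mathbb E\,\Gamma(z,z).$$
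We bound the three terms in reverse order, using that $\Gamma$ has nonnegative coefficients.

First, $\Gamma(z,z)\le4\Gamma(x,x)\le4\sum_i\|L_i\|^2\le4Z$.

Second, $y^K$ and $z^K$ are both nonnegative on the machine $i'$ of $K$, and both nonpositive on every other machine. So every term of $\Gamma(y^K,z^K)$ is nonnegative. We keep only the terms of machine $i'$ and use $1-x_{i'j}\ge1-M_K\ge0.29$ for $j\in K$. This gives $\Gamma(y^K,z^K)\ge\frac14M_KF_K\|v_K\|^2$.

Third, let $a_i$ and $b_i$ be the sums of $y_{ij}v_{ij}$ over the small jobs and over the big jobs of machine $i$, respectively. Pairs within one cluster do not appear in $\Gamma$, and Lemma 5.4(d) bounds the pairs from different clusters. Thus
$$\Gamma(y,y)\le\sum_i\big(\|a_i\|^2+2\langle a_i,b_i\rangle\big)+O(\eta Z).$$
Only clusters on machines $i'\ne i$ contribute to $a_i$. By the Cauchy–Schwarz inequality and $M_K\le1$,
$$\mathbb E\|a_i\|^2=\sum_{i'\ne i}\sum_{K\text{ on }i'}\Big\|\sum_{j\in K\text{ small on }i}x_{i'j}x_{ij}v_{ij}\Big\|^2\le\sum_{j\text{ small on }i}\ \sum_{i'\neq i}x_{i'j}\,x_{ij}^2\|v_{ij}\|^2.$$
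So $\sum_i\mathbb E\|a_i\|^2\le Q_{\rm sm}\le4\eta^2Z$. We also have $\sum_i\|b_i\|^2\le4\sum_i\|L_i\|^2\le4Z$. One more use of Cauchy–Schwarz gives $\mathbb E\,\Gamma(y,y)\le O(\eta Z)$. ∎

### 5.3 Putting All Pieces Together

We show that $\mathbb E\,\Phi(x')\le(\rho-2\cdot10^{-11})Z$ when $\eta$ is small enough.

**Case 1: $Q\le Z/10$.** Here $\Phi(x)\le2Q+\sum_i\|L_i\|^2\le Z+Q\le1.1Z$. The claim follows from Lemma 5.8.

**Case 2: $Q>Z/10$.** By (6) and Lemma 5.4, $Q\le4\eta^2Z+0.72N$. Hence $N\ge Z/10$. Lemmas 5.6–5.8 give
$$\mathbb E\,\Phi(x')\le\big(\rho+4\beta^2+O(\eta)\big)Z-\sum_K\Big[(M_K-\tfrac\theta2)^2+\tfrac12(A_KM_K-F_K)_++\tfrac\beta{20}M_KF_K\Big]\|v_K\|^2.$$
Each bracket is at least $\beta/2000$:

- If $M_K\notin[\frac14,\frac13]$, its first term is at least $0.04^2$.
- If $M_K\in[\frac14,\frac13]$ and $F_K\le\frac1{24}$, then $A_K\ge\frac13$ by Lemma 5.4(b), and its second term is at least $\frac1{48}$.
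- If $M_K\in[\frac14,\frac13]$ and $F_K>\frac1{24}$, its third term is at least $\beta/1920$.

Since $\beta/20000-4\beta^2=4.6\cdot10^{-11}$, the claim follows.

By Lemma 5.5, the second schedule has expected cost at most $(\rho-10^{-11})Z/2$ whenever $S\le\eta^{10}Z$. Otherwise, by Corollary 5.3, the first schedule has expected cost at most $(\rho-\eta^{10}/150)Z/2$. Recall that $Z/2$ is the cost of the LP solution.

Let $2\varepsilon_0=\min\{10^{-11},\eta^{10}/150\}$, and solve the configuration LP within a factor $1+\varepsilon_0/2$. The cheaper of the two schedules then has expected cost at most $\rho-\varepsilon_0$ times the LP optimum. This proves the upper bounds in Theorem 1.1.

## 6 Unrelated Machines Scheduling: Lower Bounds

### 6.1 The Time-Indexed LP

We use an instance with the shape of the tight examples in [KK86, KST17]. Let $q=1-1/\sqrt2$. There are $m$ machines and $k=\lfloor qm\rfloor$ long jobs. Each long job can run on any machine, and its size and weight are $B=\lfloor m/(2q)\rfloor$. Each machine also has $m-k$ jobs of unit size and weight that can run only there.

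The LP starts a $1/m$ fraction of every long job at time $0$ on every machine. It starts a $1/m$ fraction of every unit job at each of the times $0,\dots,m-1$. This solution is feasible, and its cost is
$$kB^2+\tfrac12m(m-k)(m+1)=\Big(\frac1{4q}+\frac{1-q}2+o(1)\Big)m^3=(\rho+o(1))m^3.$$

In any schedule, every long job shares its machine with $m-k$ unit jobs. By (1), the cost is at least
$$kB^2+kB(m-k)+\tfrac12m(m-k)^2=\big(\rho+\tfrac14+o(1)\big)m^3.$$
Since $\rho+\frac14=\rho^2$, the gap is at least $\rho$. This completes the proof of Theorem 1.2.

### 6.2 The Configuration LP

Let $n$ be a multiple of $6$. There are six pairs of machines, each consisting of a fast and a slow machine. Each pair has $n$ private jobs of weight $1$, with size $1$ on its fast machine and size $7$ on its slow machine. One long job, of size and weight $2n$, can run on any fast machine.

In the LP, each fast machine takes the long job alone with probability $1/6$, and all of its $n$ private jobs otherwise. Each slow machine takes a uniformly random sixth of its private jobs. By (1), twice the cost is
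$$8n^2+5n^2+\tfrac76n^2+O(n)=\tfrac{85}6n^2+O(n).$$

Now consider any schedule, and a pair that runs $y$ private jobs on its fast machine. If the pair does not have the long job, twice its cost is at least $y^2+7(n-y)^2\ge\frac78n^2$. If it does, twice its cost is at least
$$4n^2+(2n+y)^2+7(n-y)^2\ge4n^2+\tfrac78(3n)^2.$$
The total over the six pairs is at least $\frac{65}4n^2$. Letting $n\to\infty$ shows that the gap is at least $39/34$. This completes the proof of Theorem 1.1.

## References

- [AS04] A. Ageev and M. Sviridenko. Pipage rounding: a new method of constructing algorithms with proven performance guarantee. *J. Comb. Optim.*, 2004.
- [ASV26] M. von Aspern, A. S. Schulz and E. Vairo. Via a new LP relaxation: stronger performance guarantees for WSEPT, and an LP-based proof of Kawaguchi & Kyan. arXiv:2611.30731.
- [BDGL18] N. Bansal, D. Dadush, S. Garg and S. Lovett. The Gram–Schmidt walk: a cure for the Banaszczyk blues. *STOC*, 2018.
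- [BSS16] N. Bansal, A. Srinivasan and O. Svensson. Lift-and-round to improve weighted completion time on unrelated machines. *STOC*, 2016.
- [CCG+11] R. Cole, J. Correa, V. Gkatzelis, V. Mirrokni and N. Olver. Inner product spaces for MinSum coordination mechanisms. *STOC*, 2011.
- [CMS98] L. M. A. Chan, A. Muriel and D. Simchi-Levi. Parallel machine scheduling, linear programming, and parameter list scheduling heuristics. *Oper. Res.*, 1998.
- [FHL26] Y. Feng, W. Hu and S. Li. New convex programming technique for Nash social welfare and scheduling. arXiv:2604.24120.
- [Har24] D. G. Harris. Dependent rounding with strong negative-correlation, and scheduling on unrelated machines to minimize completion time. *SODA*, 2024.
- [HLRV26] D. G. Harris, G. Z. Li, N. Raju and R. Valieva. The Dirichlet mechanism for rounding with strong negative correlation, with applications. arXiv:2605.25078.
- [HSSZ19] C. Harshaw, F. Sävje, D. Spielman and P. Zhang. Balancing covariates in randomized experiments with the Gram–Schmidt walk design. arXiv:1911.03071.
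- [HSW01] H. Hoogeveen, P. Schuurman and G. Woeginger. Non-approximability results for scheduling problems with minsum criteria. *INFORMS J. Comput.*, 2001.
- [IL16] S. Im and S. Li. Better unrelated machine scheduling for weighted completion time via random offsets from non-uniform distributions. *FOCS*, 2016.
- [IL23] S. Im and S. Li. Improved approximations for unrelated machine scheduling. *SODA*, 2023.
- [IS20] S. Im and M. Shadloo. Weighted completion time minimization for unrelated machines via iterative fair contention resolution. *SODA*, 2020.
- [Kal16] C. Kalaitzis. An improved approximation guarantee for the maximum budgeted allocation problem. *SODA*, 2016.
- [KK86] T. Kawaguchi and S. Kyan. Worst case bound of an LRF schedule for the mean weighted flow-time problem. *SIAM J. Comput.*, 1986.
- [KST17] C. Kalaitzis, O. Svensson and J. Tarnawski. Unrelated machine scheduling of jobs with uniform Smith ratios. *SODA*, 2017.
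- [Li17] S. Li. Scheduling to minimize total weighted completion time via time-indexed linear programming relaxations. *FOCS*, 2017.
- [Li25] S. Li. Approximating unrelated machine weighted completion time using iterative rounding and computer assisted proofs. *SODA*, 2025.
- [Sku01] M. Skutella. Convex quadratic and semidefinite programming relaxations in scheduling. *J. ACM*, 2001.
- [Smi56] W. E. Smith. Various optimizers for single-stage production. *Naval Res. Logist. Quart.*, 1956.
- [SS99] J. Sethuraman and M. Squillante. Optimal scheduling of multiclass parallel machines. *SODA*, 1999.
- [SS02] A. S. Schulz and M. Skutella. Scheduling unrelated machines by randomized rounding. *SIAM J. Discrete Math.*, 2002.
- [SW00] M. Skutella and G. Woeginger. A PTAS for minimizing the total weighted completion time on identical parallel machines. *Math. Oper. Res.*, 2000.
- [SW13] M. Sviridenko and A. Wiese. Approximating the configuration-LP for minimizing weighted sum of completion times on unrelated machines. *IPCO*, 2013.
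- [TX26] W. Tong and Y. Xu. Cross-shift analysis for unrelated-machine weighted completion time: a $(1.3168+\varepsilon)$-approximation. arXiv:2608.15496.
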